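\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{say}[thm]{}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Moduli of polarized Calabi-Yau pairs in positive characteristic}
\author{Claude}
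\date{Autonomous unpublished manuscript}

\maketitle

Adding a small multiple of an ample divisor turns a Calabi-Yau pair into a stable pair. This singles out one of the many limits of a degenerating family. In characteristic 0, Koll\'ar and Xu \cite{KX} proved that the irreducible components of the resulting moduli space are projective, and Birkar \cite{Bir} proved the same for the connected components. Both proofs rest on resolution of singularities and on the minimal model program.

In characteristic $p$ the obstacle is more than a lack of these tools: by \cite{Kol23}, flat families of stable 3-folds do not form proper moduli spaces for any $p$. Proper moduli spaces are known in all dimensions when a group action reduces the question to combinatorics, as in \cite{Ale, HKT}. For surfaces see the conditional results of \cite{Pat17}.

We prove that the theorem of Koll\'ar and Xu holds in every positive characteristic and every dimension for pairs with maximal boundary whose underlying variety is globally $F$-regular. The latter is the Frobenius counterpart of being of Fano type. Neither resolution nor any part of the minimal model program is assumed. Throughout, $k$ is an algebraically closed field of characteristic $p>0$. The terminology is explained in Paragraphs~\ref{split.say}--\ref{fam.say}.

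\begin{thm}\label{main.thm}
Let $\Omega$ be the algebraic closure of a function field over $k$, and $(X,\Delta,H)$ a polarized Calabi-Yau pair of dimension $n\geq 1$ over $\Omega$. Assume that
\begin{enumerate}
\item $r(K_X+\Delta)\sim 0$ for some $r$ prime to $p$,
\item $\Delta=(z_1\cdots z_n=0)$ in local coordinates at some smooth point of $X$, and
\item $X$ is globally $F$-regular.
\end{enumerate}
Then $(X,\Delta,H)$ is the geometric generic fiber of a family of polarized Calabi-Yau pairs over a smooth, projective $k$-variety. All the fibers are Frobenius split and Cohen-Macaulay. The specializations of $(X,\Delta,H)$ are exactly the closed fibers of this family, and they have a projective coarse moduli space.
\end{thm}

Thus an irreducible family of such pairs has a canonical projective compactification by stable pairs. For smooth pairs there is a version whose hypotheses do not mention Frobenius.

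\begin{cor}\label{main.cor}
The conclusions of Theorem~\ref{main.thm} hold if $X$ is smooth, $\Delta\in|-K_X|$ is a simple normal crossing divisor with a $0$-dimensional stratum, $X\setminus\Delta$ is affine, and $H$ is an effective ample divisor that contains no stratum of $\Delta$.
\end{cor}

The affineness is automatic if $X$ is Fano. Over the complex numbers, moduli spaces of smooth pairs with maximal boundary are the subject of \cite{HKY} and, for surfaces, of \cite{AAB}.

The result falls short of the full characteristic 0 picture. We say nothing about connected components or about mixed characteristic, and we do not address the conjecture of \cite{HKY} that these spaces are covered by toric varieties. Assumption (2) can be weakened, see Theorem~\ref{ext.thm}. We were not able to remove (3).

\begin{say}[Split pairs]\label{split.say}
A {\it polarized Calabi-Yau pair} $(X,\Delta,H)$ consists of a connected, projective, semi-log-canonical pair with $K_X+\Delta\sim_{\Q}0$, and an effective, ample, $\Q$-Cartier $\Z$-divisor $H$ such that $(X,\Delta+\epsilon H)$ is semi-log-canonical for some $\epsilon>0$. Discrepancies are computed on all normal birational models, as in \cite{Kol13}.

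Let $Q$ be a power of $p$. An additive map $\phi$ is {\it $Q^{-1}$-linear} if $\phi(a^Qf)=a\phi(f)$. It is a {\it splitting} if also $\phi(1)=1$. A normal variety $X$ is {\it globally $F$-regular} if for every effective divisor $D$ there is a splitting $\OO_X(D)\to\OO_X$, for some $Q$; see \cite{SS}.

Fix a power $q>1$ of $p$. By duality, $q^{-1}$-linear maps $\OO_X\to\OO_X$ correspond to sections of $\omega_X^{[1-q]}$. So if $(q-1)(K_X+\Delta)\sim0$, then there is such a map $\sigma$ with divisor $(q-1)\Delta$. We call $(X,\Delta,H)$ a {\it split pair} if the constant $\sigma(1)$ is nonzero. We then normalize $\sigma(1)=1$, so $\sigma$ and $\Delta$ determine each other.
\end{say}

\begin{say}[Families and specializations]\label{fam.say}
A {\it split family} over a reduced $k$-scheme $B$ of finite type consists of
\begin{itemize}
\item a flat, projective morphism $f:\cX\to B$,
\item an $f$-ample relative Cartier divisor, written as $m\cH$, and
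\item a splitting $\sigma$ of the relative $q$th power Frobenius,
\end{itemize}
such that the closed fibers are split pairs. Over $\Spec A\subset B$ we view $\sigma$ as a map $\OO_{\cX}\to\OO_{\cX}\otimes_AA^{1/q}$ with $\sigma(ah)=a^{1/q}\sigma(h)$ for $a\in A$. For a line bundle $L$ on $\cX$ and smooth $B$ it gives a linear map
$$
f_*(L^q)\to \Fr^*f_*L,
$$
which is a left inverse of the $q$th power map. Here $\Fr$ is the $q$th power Frobenius of $B$.

On the smooth locus of $f$, $\sigma$ is a section of $\omega_{\cX/B}^{1-q}$. If $B$ is normal, write its divisor as $(q-1)\Delta_B$. Then $(\cX,\Delta_B,\cH)\to B$ is a stable family in the sense of \cite{KX}.

A {\it specialization} of a split pair over $\Omega$ is a closed fiber of a split family that has the given pair as its geometric generic fiber. When we speak of their moduli space, $m$ is fixed and sufficiently divisible.
\end{say}

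\begin{say}[What goes wrong with the characteristic 0 proof]
The argument in \cite{KX} takes a weakly semistable model over a projective base and passes to its canonical model. There are three problems in characteristic $p$.
\begin{itemize}
\item Weak semistable reduction is not available. Altering the total space does not help, since it destroys the Calabi-Yau condition.
\item One needs finite generation of the canonical algebra. Even with it, the fibers of the canonical model need not be stable \cite{Kol23}.
\item One cannot simply replace ``log canonical'' by ``$F$-pure.'' For $p=2$, the point $(z^2+xyz+x^2y+xy^2=0)$ is canonical and $F$-pure, but adding any divisor through it destroys $F$-purity. So $F$-adjunction and the semipositivity theorems of \cite{Pat14} do not apply to all limits.
\end{itemize}
\end{say}

We avoid the first problem by building models only near the valuations that respect $\sigma$. The second is handled by a determinant argument, Proposition~\ref{fg.prop}, and the third by Lemma~\ref{order.lem}.

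\begin{say}[Compatible valuations]\label{comp.say}
Let $\sigma$ be a $q^{-1}$-linear splitting of a field $F$. A valuation $w$ of $F$, of any rank, is {\it compatible} if
$$
q\cdot w(\sigma h)\geq w(h)\quad\mbox{for every } h\in F^*.
$$
Equivalently, its ring $\OO_w$ contains all the ratios $\sigma(h)^q/h$. These valuations play the role of the essential skeleton of \cite{NX, Tem16}. Closely related notions are studied in \cite{Can, DS}.

Let $F$ be a function field over an algebraically closed field, and $z=(z_1,\dots,z_n)$ a $p$-basis. Define $\sigma_z\bigl(\sum_{0\leq\alpha_i<q}h_\alpha^qz^\alpha\bigr):=h_0$. This corresponds to the form $(dz_1/z_1\wedge\dots\wedge dz_n/z_n)^{1-q}$, and
\begin{equation}\label{g.eq}
\sigma(h)=\sigma_z(gh),\quad\mbox{where}\quad g=\textstyle{\sum_{0\leq\alpha_i<q}}\ \sigma(z^\alpha)^q/z^\alpha.
\end{equation}

On a normal model $Y$ of $F$, write the divisor of $\sigma$ as $(q-1)\Delta_Y$. Let $D$ be a divisor over $Y$ with log discrepancy $a(D)$ for $(Y,\Delta_Y)$. Choose coordinates $z$ at a general point of $D$ such that $D=(z_1=0)$. Then $\ord_Dg=-(q-1)a(D)$, hence
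\begin{equation}\label{disc.eq}
\ord_D\bigl(\sigma(h)^q/h\bigr)\geq-(q-1)a(D).
\end{equation}
Taking $h=1$ gives $a(D)\geq0$. If $a(D)=0$ then $\ord_D$ is compatible.

For a proper model $Y$ and an effective $\Q$-Cartier divisor $H$ on it, consider the following condition.
\begin{itemize}
\item[$(*)$] Every compatible valuation that is trivial on the ground field has its center in $Y\setminus H$.
\end{itemize}
By Lemma~\ref{star.lem} it holds for each irreducible component of a split pair.
\end{say}

Theorem~\ref{main.thm} follows from the next three statements.

\begin{thm}\label{ext.thm}
Let $B_0$ be a $k$-variety, $\Omega$ the algebraic closure of $k(B_0)$, and $(X,\Delta,H)$ a split pair over $\Omega$ with $X$ globally $F$-regular. Assume that every valuation of $\Omega$ with a center on $B_0$ extends to a compatible valuation of $\Omega(X)$.

Then there are a projective alteration $B\to B_0$ with $B$ smooth, and a split family $f:\cX\to B$ with geometric generic fiber $(X,\Delta,H)$. Its fibers are Cohen-Macaulay, and one value of $\epsilon$ works for all of them. Condition $(*)$ holds for each irreducible component of the geometric fiber over any point of $B$.
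\end{thm}

\begin{lem}\label{uniq.lem}
Let $0\in C$ be a smooth curve. Let $\cX\to C$ and $\cX'\to C$ be flat and projective, with divisors and splittings as in Paragraph~\ref{fam.say}. Assume that the fibers over $0$ are split pairs and the generic fibers are geometrically normal. Then every isomorphism of the generic fibers that respects the divisors and the splittings extends over $0$.
\end{lem}

\begin{lem}\label{nef.lem}
If $B$ is projective in Theorem~\ref{ext.thm}, then $f_*\OO_{\cX}(m\cH)$ is a nef vector bundle for sufficiently divisible $m$.
\end{lem}

\begin{say}[Proof of Theorem~\ref{main.thm} and Corollary~\ref{main.cor}]
Choose $q$ such that $r$ divides $q-1$, and let $x$ be the point in (2). There $\sigma=\sigma_z(g\,\cdot)$ with $g$ a unit, so $\sigma(1)=g(x)^{1/q}\neq0$. Thus the pair is split, and after normalizing $g(x)=1$.

Let $v$ be a valuation of $\Omega$. For $0\neq h\in\OO_{X,x}$ let $\lambda z^\alpha$ be the lexicographically lowest term of its Taylor series, and set $w(h):=(\alpha,v(\lambda))$, ordered lexicographically. This is a valuation extending $v$. The series of $\sigma(h)^q$ consists of those terms of $gh$ whose exponents lie in $q\Z^n$. So its lowest term is $\lambda z^\alpha$ or has a larger exponent, and $w$ is compatible. Theorem~\ref{ext.thm}, applied to a projective $B_0$, gives the family $f:\cX\to B$.

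Consider a closed fiber of another such family, over $b'\in B'$. The two families become isomorphic over a dense open subset of a common alteration, which we can take proper over $B'$. Choose a smooth curve mapping to it that meets this open set and has a point over $b'$. By Lemma~\ref{uniq.lem} our fiber is also a fiber of $f$.

\medskip
{\it The moduli space.} Set $L:=\OO_{\cX}(m\cH)$, $V:=f_*L$ and $N:=\operatorname{rank}V$. For sufficiently divisible $m$, the following hold on every fiber: $L$ is very ample, its powers have no higher cohomology, its section ring is generated in degree 1, and $\Fr_*(L^q)$ is globally generated. By the last condition, $\sigma$ is determined by the map $\Sym^qV\to\Fr^*V$.

Let $\cP\to B$ be the frame bundle of $V$, and $G:=\mathrm{GL}_N$. The embedded fiber, the equation of $m\cH$ and the splitting give a $G$-equivariant morphism
$$
\cP\to \operatorname{Hilb}(\PP^{N-1})\times k^N\times\Hom\bigl(\Sym^qk^N,\Fr^*k^N\bigr).
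$$
Let $Z$ be its image and $\bar Z$ the closure of $Z$. The $G$-orbits in $Z(k)$ are the isomorphism classes of specializations.

We claim that $Z$ is open in $\bar Z$ and $\cP\to Z$ is proper. Embed $\cP$ as a dense open subset of a variety $\bar\cP$ that is proper over $B\times\bar Z$. It is enough to show that no point of $\bar\cP\setminus\cP$ maps to $Z$. Otherwise take a smooth curve $0\in C$ through such a point whose general point is general in $\cP$. We get two families over $C$, one from $B$ and one from $\bar Z$, with the same generic fiber. On the second one the splitting is regular along the special fiber, since it is regular on $\Sym^qk^N$, which generates $\Fr_*\OO(q)$ there. By Lemma~\ref{uniq.lem} the families are isomorphic. So the frame extends over $0$, and $0$ maps to $\cP$, a contradiction.

The composite $G\times\cP\to\cP\times\cP\to Z\times Z$ is proper, and it factors through the surjection onto $G\times Z$. Hence $G$ acts properly on $Z$, in particular with finite stabilizers. By \cite{KM} there is a separated quotient algebraic space $\mathbf M:=Z/G$. This is the coarse moduli space. It is proper since $B\to\mathbf M$ is onto.

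\medskip
{\it Projectivity.} We use the method of \cite[Sec.3]{Kol90}. For $d\gg1$ consider the surjection
$$
\Sym^dV\otimes V\otimes\Sym^qV\to\cQ:=f_*(L^d)\otimes(V/\OO_B)\otimes\Fr^*V,
$$
where $\OO_B\subset V$ is spanned by the equation of $m\cH$. Its kernel at a point determines the embedded pair. By Lemma~\ref{nef.lem}, $\det\cQ$ is nef. The same construction works on $Z$, and since the stabilizers are finite, a power of $\det\cQ$ descends to $\mathbf M$. By the Nakai-Moishezon criterion it remains to show that $\det\cQ$ is big on every normal, projective $Y\to B$ that is generically finite over its image in $\mathbf M$.

Let $\PP\to Y$ be the bundle of lines in $V^{\oplus N}$. Its general point is a frame up to scalar. So the above kernel defines a rational map from $\PP$ to a Grassmannian, and this map is generically finite. It is given by sections of $\det\cQ\otimes\OO_{\PP}(j)$ for some $j>0$, so this line bundle is big. Hence for $M$ ample on $Y$ and suitable $a,b>0$ there is a nonzero map
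$$
\bigl(\Sym^b((V^{\oplus N})^*)\bigr)^*\to(\det\cQ)^a\otimes M^{-1}.
$$
The source is a divided power of a nef bundle, so it is nef. Thus the target is pseudo-effective and $\det\cQ$ is big. This proves Theorem~\ref{main.thm}.

In Corollary~\ref{main.cor}, the pair $(X,\Delta+\epsilon H)$ is $F$-pure for small $\epsilon$ by Fedder's criterion, hence log canonical \cite{HW}. As we saw, (1--2) imply that $X$ is split along $\Delta$. Since $X\setminus\Delta$ is smooth and affine, (3) follows from \cite[3.9]{SS}. \qed
\end{say}

Next we construct the local models that replace semistable reduction.

\begin{lem}\label{chart.lem}
Let $F$ be a function field of dimension $n$ over an algebraically closed field $\Omega$, with a splitting $\sigma$. Let $w$ be a compatible valuation and $v:=w|_\Omega$. Then every finite subset of $\OO_w$ lies in a finitely presented $\OO_v$-algebra $W\subset\OO_w$ such that
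\begin{enumerate}
\item $W$ has fraction field $F$ and $W\otimes\Omega$ is normal,
\item $W$ is flat over $\OO_v$ with geometrically reduced fibers, and
\item $\sigma(W)\subset W$.
\end{enumerate}
\end{lem}

Proof. For $u\in F^*$, the map $h\mapsto\sigma(h/u)^qu$ is an $F^q$-linear projection onto the line $F^qu$, and it does not decrease $w$. So in any subspace containing $u$ this line has a $w$-orthogonal complement. By induction $F$ has an orthogonal basis over $F^q$. Writing $\Gamma$ for value groups and $\kappa$ for residue fields, we get
$$
q^n\leq[\Gamma_w:q\Gamma_w]\cdot[\kappa_w:\kappa_w^q]\leq q^{\rho+\tau},
$$
where $\rho$ is the rational rank of $\Gamma_w/\Gamma_v$ and $\tau$ is the transcendence degree of $\kappa_w/\kappa_v$. Since always $\rho+\tau\leq n$, we conclude that $w$ is an Abhyankar valuation over $v$.

As $\Omega$ is algebraically closed, the theorem on inertial generation \cite[3.4]{KK} applies. It gives a transcendence basis $z$ such that the monomials $\lambda z^\alpha$ take every value in $\Gamma_w$,
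$$
w\bigl(\textstyle{\sum}\lambda_\alpha z^\alpha\bigr)=\min_\alpha w(\lambda_\alpha z^\alpha),
$$
and $F$ lies in the inertia field of $\Omega(z)$. That is, $\OO_w$ is a localization of an \'etale algebra over $\OO':=\OO_w\cap\Omega(z)$. In particular $z$ is a $p$-basis.

Given monomials $e_1,\dots,e_l\in\OO_w$ whose exponents generate $\Z^n$, let $P$ be the $\OO_v$-span of the monomials $e$ that satisfy an equation
$$
e^j=\lambda\textstyle{\prod} e_i^{n_i}\quad\mbox{with }\lambda\in\OO_v,\ j>0,\ n_i\geq0.
$$
These algebras form a directed system, and $\OO'$ is a localization of their union.

Each $P$ is finitely generated. Indeed, suppose that the exponents of the $e_i$ with $n_i>0$ are dependent. Then $\prod e_i^{r_i}=\mu\in\Omega^*$ for a nonzero vector $r$ supported on these indices. We can choose its sign such that $\mu\in\OO_v$ and some $r_i>0$, because $\mu$ is a unit if $\mu\in\OO_v$ and all $r_i\leq0$. After raising the equation to a power, this relation eliminates one of the $e_i$. Once the exponents are independent, $e$ is the product of an element of $\OO_v$, of powers of the $e_i$, and of one of the finitely many monomials $\prod e_i^{s_i}$ with $0\leq s_i<1$. Being flat, $P$ is even finitely presented \cite[I.3.4.7]{RG}.

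If a monomial satisfies $e^j\in\lambda P$ then $e\in\lambda^{1/j}P$. The fibers of $P$ are $\Z^n$-graded, so this shows that they are reduced. They are geometrically reduced since the residue fields of $\OO_v$ are algebraically closed. Moreover $P\otimes\Omega$ is a normal toric ring and $\sigma_z(P)\subset P$.

By \eqref{g.eq}, $g\in\OO_w$. So for large $P$ there is an \'etale $P$-algebra $W\subset\OO_w$ with fraction field $F$ that contains $g$ and the given finite set. Then (1--2) hold. Since $W$ is \'etale, $W=P\cdot W^q$. Thus $\sigma_z(W)\subset W$, which gives (3). \qed

\begin{lem}\label{star.lem}
In the notation of Paragraph~\ref{comp.say}, if $(Y,\Delta_Y+\epsilon H)$ is log canonical for some $\epsilon>0$, then $(*)$ holds.
\end{lem}

Proof. Assume that a compatible $w$, trivial on the ground field, has its center in $H$. Choose an affine neighborhood $U$ of the center on which $mH=(h=0)$. In the previous proof, take a monomial $e$ with $w(e)=w(h)>0$. Arrange that $e\in P$, and that $W$ contains $\OO(U)$ and $(h/e)^{\pm1}$. Then $h$ vanishes along a divisor $D\subset\Spec W$ that lies over the toric boundary of $\Spec P$. Since $g\in W$, we have $a(D)\leq0$. This contradicts the assumption. \qed

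\medskip

The following takes the place of the minimal model program. The first half of the proof is the standard argument for the positivity of the $F$-signature \cite{AL, PT}, carried out in a ring not yet known to be Noetherian.

\begin{prop}\label{fg.prop}
Let $S=\oplus_{m\geq0}S_m$ be a graded domain such that $S_0$ is a finitely generated $k$-algebra and each $S_m$ is a finite $S_0$-module. Let $0\neq t\in S_0$. Assume that
\begin{enumerate}
\item $S[1/t]$ is finitely generated,
\item $S=\{h\in S[1/t]: v_i(h)\geq0\ \forall i\}$ for finitely many divisorial valuations $v_i$ with $v_i(t)>0$, and
\item for every homogeneous $0\neq c\in S$ there is a $Q^{-1}$-linear $\chi:S\to S$ with $\chi(c)=1$, for some $Q$.
\end{enumerate}
Then $S$ is finitely generated.
\end{prop}

Proof. Let $E$ be the fraction field of $S$ and $d$ its transcendence degree. The rings $S[1/t]$ and $\OO_{v_i}$ are finite over their $Q$th powers. So (1--2) imply that
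\begin{equation}\label{clear.eq}
\mbox{if a $Q^{-1}$-linear $\phi$ preserves $S[1/t]$, then $t^j\phi$ preserves $S$ for $j\gg1$.}
\end{equation}

Choose a $p$-basis of $E$ consisting of homogeneous elements $z_1,\dots,z_d\in S$, and set $C:=\sum\deg z_i$. For each $Q$ define $\phi_\alpha$ by
$$
h=\textstyle{\sum_{0\leq\alpha_i<Q}}\ \phi_\alpha(h)^Qz^\alpha.
$$
These maps send homogeneous fractions to homogeneous fractions. For $Q=p$, clearing denominators and using \eqref{clear.eq} gives a homogeneous $0\neq c_1\in S$ with $c_1\phi_\alpha(S)\subset S$ for all $\alpha$. Then $\phi_\alpha(c_1^{-2}S)=c_1^{-1}\phi_\alpha(c_1^{p-2}S)\subset c_1^{-2}S$. The maps for larger $Q$ are composites of these. So $c:=c_1^2$ satisfies $c\,\phi_\alpha(S)\subset S$ for every $Q$ and $\alpha$.

Choose a $Q_0^{-1}$-linear $\chi$ with $\chi(c)=1$. Passing to a graded component, we may assume that it sends degree $j$ to degree $(j-\deg c)/Q_0$. Now fix $Q:=pQ_0^d$ and set $\Phi_\alpha:=\chi\circ(c\,\phi_\alpha)$. These are $Q^d$ maps $S\to S$. They are $(QQ_0)^{-1}$-linear, they send degree $j$ to degree $(j-\deg z^\alpha)/(QQ_0)$, and $\Phi_\alpha(z^\beta)=\delta_{\alpha\beta}$.

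Let $x\in S_m$ with $m>QC$, and set $y:=x^{Q_0}$. Consider the square matrix
$$
M_{(i,\alpha),(j,\beta)}:=\Phi_\alpha\bigl(y^{Q-i}\cdot y^jz^\beta\bigr),\qquad 0\leq i,j<Q.
$$
Its size $Q^{d+1}$ is larger than $(QQ_0)^d=[E:E^{QQ_0}]$. Thus the elements $y^jz^\beta$ are linearly dependent over $E^{QQ_0}$, and $\det M=0$.

For $0<l<Q$ the degree of $\Phi_\alpha(y^lz^\beta)$ is at most $(1-\frac1Q)m+C<m$. Since $y^Q=x^{QQ_0}$, the $(i,j)$ block of $M$
\begin{itemize}
\item is $x$ times the identity if $j=i$,
\item has entries in $x\cdot S_{<m}$ if $j>i$, and
\item has entries in $S_{<m}$ if $j<i$.
\end{itemize}
Every nonzero term of the determinant other than the diagonal one uses an entry with $j<i$. Hence $\det M=0$ is a monic equation for $x$ over the algebra generated by $S_{<m}$.

By induction on $m$, $S$ is integral over the finitely generated algebra $S'$ generated by $S_{\leq QC}$. The integral closure of $S'$ in $E$ is a finite $S'$-module, and so is $S$. \qed

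\begin{say}[Proof of Theorem~\ref{ext.thm}]
We may assume that $\dim B_0>0$. Set $F:=\Omega(X)$, and let $\Sigma$ be the set of compatible valuations of $F$ that have a center on $B_0$.

\medskip
{\it Step 1: Finitely many charts.} Let $w\in\Sigma$. The valuation ring $\Omega\cdot\OO_w$ is again compatible, so it contains $\OO(X\setminus H)$ by Lemma~\ref{star.lem}. Thus we can choose $W$ in Lemma~\ref{chart.lem} such that $\OO(X\setminus H)\subset W\otimes\Omega$.

By the usual limit arguments, $W=W_w\otimes_{A_w}\OO_v$, where $A_w\subset\OO_v$ is a finitely generated $k$-algebra, and $W_w$ is a finitely generated, flat $A_w$-algebra with geometrically reduced fibers. Since $W_w$ is finite over $A_w\cdot W_w^q$, enlarging $A_w$ achieves that $\sigma(W_w)\subset W_w\otimes A_w^{1/q}$.

Over an affine open subset of $B_0$, $\Sigma$ is the space of all valuation rings that contain a certain subring of $F$. Hence it is quasi-compact. So there are finitely many of these pairs $(A_j,W_j)$ such that every $w\in\Sigma$ is nonnegative on some $W_j$. (This way of patching is borrowed from \cite{Tem10}.)

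By \cite{dJ} we can choose a projective alteration $B\to B_0$ with $B$ smooth, such that all our data are defined over $K:=k(B)$, and $B$ maps to a projective closure of each $\Spec A_j$. Let $B_j\subset B$ be the preimage of $\Spec A_j$, and set
$$
\cV:=\textstyle{\coprod_j}\ \Spec W_j\times_{\Spec A_j}B_j.
$$
Then $\cV\to B$ is flat, with geometrically reduced fibers and normal generic fiber. So $\cV$ is normal. Each of its components has function field $K(X)$. Every $w\in\Sigma$ has a center on $\cV$. By our assumption on valuations, $\cV\to B$ is therefore surjective.

\medskip
{\it Step 2: The algebra.} Write the section ring of $H$ as
$$
R:=\oplus_{m\geq0}H^0(X_K,mH)\,\theta^m\subset K(X)[\theta].
$$
For $U\subset B$ open, let $\cS(U)\subset R$ consist of the elements whose coefficients are regular on $\cV_U$. This is a quasi-coherent sheaf of graded algebras with generic stalk $R$. It contains $\theta$, and $\cS_0=\OO_B$.

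Fix $U=\Spec A$ and set $S:=\cS(U)$. Extend $\sigma$ by $\sigma(h\theta^j):=\sigma(h)\theta^{j/q}$ if $q\mid j$, and by $0$ otherwise. Since $A^{1/q}$ is flat over $A$, the same construction over $A^{1/q}$ gives $S\otimes A^{1/q}$. Hence $\sigma(S)\subset S\otimes A^{1/q}$. So for $Q=q^e$, every $\lambda\in\Hom_A(A^{1/Q},A)$ gives a $Q^{-1}$-linear map
$$
\psi_\lambda:=(1\otimes\lambda)\circ\sigma^e:S\to S,\quad\mbox{with }\psi_\lambda(a)=\lambda(a^{1/Q})\mbox{ for }a\in A.
$$

\medskip
{\it Step 3: Finite generation.} We check the assumptions of Proposition~\ref{fg.prop}. Choose a finitely generated graded $A$-algebra $R'\subset S$ with $R'\otimes K=R$, and a nonempty affine open $\Spec W\subset\cV_U$. By generic freeness \cite[8.1]{HR}, $W[\theta]/R'$ becomes free after inverting some $0\neq t\in A$. Then $S[1/t]=R'[1/t]$. Since $\cV$ is normal, $S$ is cut out of this ring by the finitely many components of $(t=0)\subset\cV_U$. This gives (1--2).

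Let $D$ be a component of $(t=0)\subset U$. The fiber of $\cV$ over its generic point is nonempty and generically smooth. So the sections of $\cV$ over the strict henselization of $\OO_{B,D}$ are dense in $X$. Evaluating at finitely many of them shows that $S_m\otimes\OO_{B,D}$ is a finite module. Hence $S_m\subset t^{-j}(R'_m)^{**}$ for some $j$, and $S_m$ is a finite $A$-module.

For (3), let $c=u\theta^m$. Global $F$-regularity gives a $Q^{-1}$-linear splitting $\phi:\OO_X(\operatorname{div}u+mH)\to\OO_X$. Set
$$
\Phi(h\theta^j):=\phi(h/u)\,\theta^{(j-m)/Q}\quad\mbox{if }Q\mid j-m,
$$
and $0$ otherwise. This maps $R$ to $R\otimes\Omega$ and $c$ to 1. Composing with a $K$-linear retraction $\Omega\to K$, we may assume that $\Phi$ preserves $R$. Clearing denominators and using \eqref{clear.eq}, we find $0\neq a\in A$ such that $a\Phi$ preserves $S$. Since $A$ is regular, there is a $\lambda$ with $\psi_\lambda(a)=1$. Then $\chi:=\psi_\lambda\circ(a\Phi)$ sends $c$ to 1.

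Thus $S$ is finitely generated. Applying (3) to a $c$ with $S[1/c]$ regular shows that $S$ is strongly $F$-regular. So $S$ and the degree 0 parts of its localizations are normal and Cohen-Macaulay; see \cite[3.1, 3.3]{HH}. Set
$$
f:\cX:=\Proj_B\cS\to B.
$$
For sufficiently divisible $m$, $\theta^m$ defines an $f$-ample Cartier divisor $m\cH$. The functions on $\cX_U\setminus\cH$ are regular on $\cV_U$. Therefore
\begin{equation}\label{center.eq}
\mbox{every $w\in\Sigma$ has its center in $\cX\setminus\cH$.}
\end{equation}

\medskip
{\it Step 4: Flatness.} This is a Frobenius version of \cite[Cor.10]{KNX}. Localize $A$ at a closed point, with regular parameters $y_1,\dots,y_s$. For each $Q=q^e$ there is a $\lambda$ such that $\psi_\lambda\bigl((y_1\cdots y_s)^{Q-1}\bigr)=1$. Let $\mathfrak m$ be the maximal ideal of the localization of $S$ at a minimal prime of $(y_1,\dots,y_s)$, and $l$ its height. Then
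$$
(y_1\cdots y_s)^{Q-1}\notin\mathfrak m^{[Q]}.
$$
On the other hand $\mathfrak m$ has a reduction with $l$ generators, so $\mathfrak m^{lQ+j}\subset\mathfrak m^{[Q]}$ for some $j$ independent of $Q$. Hence $l\geq s$. Since $S$ is Cohen-Macaulay, $y_1,\dots,y_s$ is a regular sequence.

So $f$ is flat, with Cohen-Macaulay fibers. They are connected by Zariski's theorem. By Step 2, $\sigma$ is a relative splitting of $f$. Thus the geometric fibers are split, hence reduced.

\medskip
{\it Step 5: The fibers in codimension 1.} A splitting is nonzero at each generic point of a fiber. So the divisor of $\sigma$ contains no component of a fiber, and it is $q-1$ times the closure $\Delta_B$ of $\Delta$.

Let $b\in B$ be a closed point, and $C\subset B$ a general smooth curve germ through $b$, with coordinate $t$. Then $\cX_C$ is normal. Composing $\sigma$ with the splitting $\sigma_t$ of $C$ gives a splitting of $\cX_C$ with divisor $(q-1)(X_b+\Delta_C)$. By \eqref{disc.eq}, $(\cX_C,X_b+\Delta_C)$ is log canonical. The classification of log canonical surface pairs \cite[2.31--32]{Kol13} now shows that $X_b$ has only nodes in codimension 1, and that $\Delta_C$ does not contain them. So $X_b$ is demi-normal and its splitting has divisor $(q-1)\Delta_b$. On the normalization of a component $Y\subset X_b$, the divisor $\Delta_Y$ is the sum of the conductor and of the pull-back of $\Delta_b$.

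\medskip
{\it Step 6: The polarization.} Let $b\in B$ be any point and $Y$ a component of the fiber over $\overline{k(b)}$. Choose a valuation $v$ of $\Omega$ with center $b$ and residue field $\overline{k(b)}$. The scheme $\cX\times_B\Spec\OO_v$ is smooth over $\OO_v$ at the generic point of $Y$. Its local ring there is the ring of a valuation $w_Y$ of $F$, with value group $\Gamma_v$. This ring is preserved by $\sigma$.

The ratio $\sigma(h)^q/h$ does not change if we multiply $h$ by a constant, so we may assume that $w_Y(h)=0$. Then the ratio lies in $\OO_{w_Y}$, and its residue is the corresponding ratio on $Y$. Hence the composite of $w_Y$ with any compatible valuation of $Y$, trivial on the ground field, is in $\Sigma$. Now \eqref{center.eq} gives $(*)$ for $Y$. In particular $Y\not\subset\cH$.

Finally assume that no $\epsilon$ works for all fibers. Then there are components $Y_i$ and divisors $D_i$ over them such that
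$$
h_i:=\ord_{D_i}(m\cH)>i\cdot a(D_i).
$$
Let $w_i$ be the composite of $w_{Y_i}$ and $\ord_{D_i}$. Its value group contains that of $\ord_{D_i}$. Fix a nonprincipal ultrafilter on the indices, and set
$$
\OO:=\{u\in F:\mbox{ for each $j\geq1$, }\ j\cdot w_i(u)\geq-h_i\mbox{ for almost all $i$}\}.
$$
This is a valuation ring. By \eqref{disc.eq} it contains every $\sigma(h)^q/h$. Almost all the $w_i$ have their center in the same affine open subset of $\cX$, on which $m\cH=(u=0)$. Then $\OO$ contains the coordinate ring of this open set, but it does not contain $1/u$. This contradicts \eqref{center.eq}.

So every $(X_b,\Delta_b+\epsilon H_b)$ is semi-log-canonical, for a fixed $\epsilon>0$. In particular $f$ is smooth at the generic points of $H_b$. Since $\cH$ is the closure of $H$, it is Cartier there, and $H_b$ is a $\Z$-divisor. \qed
\end{say}

The next lemma replaces both inversion of adjunction and the semipositivity theorem. The operation $\nu\mapsto\nu_x$ in its proof is a standard way to produce multiplicative seminorms, cf.\ \cite[Chap.1]{Ber}.

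\begin{lem}\label{order.lem}
Let $\Lambda$ be a domain with a splitting $\sigma$. Let $\nu:\Lambda\to{\mathbb R}\cup\{\infty\}$ be finite on nonzero elements, with $\nu(0)=\infty$, $\nu(1)=0$ and
$$
\nu(g+h)\geq\min\{\nu(g),\nu(h)\},\quad \nu(gh)\geq\nu(g)+\nu(h),\quad q\cdot\nu(\sigma h)\geq\nu(h).
$$
Let $\Lambda_0\subset\Lambda$ be a subring on which $\nu\geq0$. Let $a,b\in\Lambda$ be nonzero, and assume that $w(a)\geq w(b)$ for every compatible valuation $w$ of the fraction field that is nonnegative on $\Lambda_0$. Then there is a $0\neq c\in\Lambda$ such that
$$
\nu(ca^N)\geq\nu(c)+N\nu(b)\quad\mbox{for every }N\geq1.
$$
\end{lem}

Proof. By assumption $a/b$ is integral over the ring generated by $\Lambda_0$ and finitely many nonzero ratios $\sigma(h_i)^q/h_i$, where we can take $h_i\in\Lambda$. Set $c:=b\prod_ih_i\,\sigma(h_i)$ and $y:=ca^N$.

Since $\sigma(x^q)=x$, we have $\nu(x^q)=q\nu(x)$, and therefore $\nu(x^j)=j\nu(x)$ for every $j$. If $\nu(x)$ is finite, set
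$$
\nu_x(h):=\lim_{j\to\infty}\bigl(\nu(hx^j)-j\nu(x)\bigr).
$$
The sequence is nondecreasing, so $\nu_x\geq\nu$. The function $\nu_x$ may be infinite on nonzero elements, but it satisfies the other conditions imposed on $\nu$. For the last one use $\sigma(h)x^j=\sigma(hx^{qj})$. Furthermore $x$ is {\it multiplicative} for $\nu_x$, that is, $\nu_x(hx)=\nu_x(h)+\nu_x(x)$ for all $h$, and $\nu_x(x)=\nu(x)$. An element that was multiplicative for $\nu$ remains so, with the same value.

Apply this operation first to $y$, then in turn to its factors $a,b,h_i,\sigma(h_i)$. Their values stay finite, because the value of $y$ does not change. We get $\nu'\geq\nu$ with $\nu'(y)=\nu(y)$, for which all these elements are multiplicative. It extends to $\Lambda[1/y]$ and is nonnegative on $\Lambda_0$ and on the $\sigma(h_i)^q/h_i$. The integral equation then gives $\nu'(a/b)\geq0$. Thus
$$
\nu(y)=\nu'(c)+N\nu'(a)\geq\nu(c)+N\nu(b). \eqno{\qedsymbol}
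$$

\begin{say}[Proof of Lemma~\ref{uniq.lem}]
Localize $C$ at $0$. Both total spaces are normal, and we identify their function fields. As in Step 5 above, $\sigma$ and a coordinate on $C$ give a splitting $\psi$ of this field. It preserves both structure sheaves and the ideals of all the components of the special fibers. On these fibers it induces the given splittings.

Let $D$ be a component of $X_0$ and $\xi\in\cX'$ its center. We claim that $\xi\notin\cH'$. Let $Y\subset X'_0$ be a component containing $\xi$, and set $\Lambda=\Lambda_0:=\OO_{Y,\xi}$. For $h\in\Lambda$ define
$$
\nu(h):=\sup\{\ord_D\tilde h:\ \tilde h\in\OO_{\cX',\xi}\mbox{ lifts }h\}.
$$
This is finite for $h\neq0$, since by Izumi's theorem \cite{Ree} a function with large $\ord_D$ lies in a large power of the maximal ideal. As $\ord_D$ is compatible with $\psi$, the function $\nu$ satisfies the conditions of Lemma~\ref{order.lem}. By Lemma~\ref{star.lem} we can apply it with $a=1$ and $b$ a local equation of $m\cH'$. We get $\nu(b)\leq0$, which proves the claim.

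Thus a rational function on $\cX'$ that has poles only along $\cH'$ is regular at the generic points of $X_0$. Hence $H^0(\cX',jm\cH')\subset H^0(\cX,jm\cH)$ for every $j$. By symmetry these are equal, and taking $\Proj$ gives $\cX\cong\cX'$. \qed
\end{say}

\begin{say}[Proof of Lemma~\ref{nef.lem}]
First we show that $L:=\OO_{\cX}(m\cH)$ is nef. Otherwise there are a smooth, projective curve $C$, finite over its image in $B$, and a section $\Gamma\subset\cX_C$ with $(L\cdot\Gamma)<0$. After a finite cover we may assume that the components of the generic fiber are geometrically irreducible. Let $Y\subset\cX_C$ be a component containing $\Gamma$. Set
$$
\cE_j:=f_*(L^j|_Y),\qquad\Lambda_0:=\overline{k(C)},\qquad\Lambda:=\oplus_{j\geq0}\cE_j\otimes\Lambda_0.
$$
A splitting preserves minimal primes. So $\sigma$ gives maps $\cE_{qj}\to\Fr^*\cE_j$ and a splitting of the domain $\Lambda$.

Let $\cE$ be a vector bundle on $C$. A nonzero vector $s\in\cE\otimes\Lambda_0$ spans a line subbundle on some finite cover $C'\to C$. Let $\deg s$ be its degree divided by $\deg(C'/C)$, and set
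$$
\nu(s):=\sup\bigl\{\min_i\deg s_i:\ s=\textstyle{\sum}s_i\bigr\}.
$$
This is finite. It does not decrease under maps of bundles, is superadditive for tensor products, and gets multiplied by $q$ under $\Fr^*$. Extend $\nu$ to $\Lambda$ by taking the minimum over the homogeneous components. Then the conditions of Lemma~\ref{order.lem} hold.

Let $b\in\Lambda_1$ be the equation of $m\cH$. It is a global section, so $\nu(b)\geq0$. Let $a\in\Lambda_1$ be nonzero at the generic point of $\Gamma$. By $(*)$, Lemma~\ref{order.lem} applies. Passing to a homogeneous component, we get $0\neq c\in\Lambda_l$ such that $\nu(ca^N)$ is bounded from below.

Choose an infinitesimal neighborhood $\Gamma'\subset Y$ of $\Gamma$ on whose generic fiber $c$ is nonzero, and remove its torsion over $C$. Then $\OO_{\Gamma'}$ has a finite filtration whose quotients are vector bundles $\mathcal G_i$ on $\Gamma$. The image of $ca^N$ in $f_*(L^{l+N}|_{\Gamma'})\otimes\Lambda_0$ is nonzero, and this bundle is a successive extension of the $\mathcal G_i\otimes L^{l+N}|_\Gamma$. Hence
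$$
\nu(ca^N)\leq N(L\cdot\Gamma)+\mbox{constant},
$$
a contradiction. So $L$ is nef.

Now let $C\to B$ be any smooth, projective curve. On $\cX_C$, the sum of $L$ and a fiber is ample. By Fujita vanishing \cite{Fuj} there is a line bundle $M$ on $C$ such that $H^1\bigl(C,f_*(L^j)\otimes M\bigr)=0$ for all $j\gg1$. Thus the degrees of the quotient line bundles of $f_*(L^j)$ have a lower bound independent of $j\gg 1$. If $N$ is a quotient line bundle of $f_*L$, then $\sigma^e$ exhibits $N^{q^e}$ as a quotient of $f_*(L^{q^e})$. Letting $e\to\infty$ gives $\deg N\geq0$. \qed
\end{say}

\end{document}
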